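\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thmzero}{Theorem 0}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The polynomial Carleson operator]{The Polynomial Carleson Operator:\\ Sharp Dependence on the Degree and Bounds Near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

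\begin{abstract}
We prove that the Carleson operator with polynomial phases of degree at most $d$ has $L^p$ norm of exact order $1+\log d$, and that its weak-$L^p$ norm is $O((1+\log d)/(p-1))$ as $p\to1$. The upper bounds hold for every Calder\'on--Zygmund operator on $\R^n$. The proof counts the relevant phases by a tensor power argument.
\end{abstract}

\maketitle

\section{\bf Introduction}

Our subject goes back to Luzin's problem on the almost everywhere convergence of Fourier series. For $f\in C^1(\TT)$, $\TT=[-\frac12,\frac12]$, consider
\begin{equation}\label{Cd}
C_df(x):=\sup_{\deg P\le d}\left|\,\mathrm{p.v.}\int_{\TT}e^{iP(y)}f(x-y)\,\frac{dy}{y}\right|,
\end{equation}
where $P$ runs over real polynomials. The theorem of Carleson \cite{Ca} and Hunt \cite{Hu} says that $C_1$ is bounded on $L^p$ for $1<p<\infty$; see \cite{Fe,LT} for other proofs. Stein conjectured that this remains true for every $d$. Phases with no linear term were treated by Stein \cite{St} and by Stein and Wainger \cite{SW}. Lie proved in \cite{L1} that $C_2$ is of weak type $(2,2)$, and he settled the conjecture in \cite{L2}. Zorin-Kranich \cite{ZK} then extended it to the following setting.

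Let $T$ be a Calder\'on--Zygmund operator on $\R^n$. That is, $T$ is bounded on $L^2$ and is given off the diagonal by a kernel with $|\K(x,y)|\lesssim|x-y|^{-n}$ and, for some $0<\alpha\le1$,
\[
|\K(x,y)-\K(x',y)|+|\K(y,x)-\K(y,x')|\lesssim\frac{|x-x'|^\alpha}{|x-y|^{n+\alpha}}\quad\text{if }2|x-x'|\le|x-y|.
\]
Let $\PP_d$ be the space of real polynomials on $\R^n$ of degree at most $d$, and set
\[
T_df(x):=\sup_{P\in\PP_d}\ \sup_{0<r_1<r_2<\infty}\left|\int_{r_1<|x-y|<r_2}\K(x,y)e^{iP(y)}f(y)\,dy\right|.
\]

\begin{thmzero}[\cite{L2,ZK}]
For every $d\ge1$ and $1<p<\infty$, the operator $T_d$ is bounded on $L^p(\R^n)$.
\end{thmzero}

This leaves open how large the bound is. The first question is its growth in $d$. For $f\equiv1$, \eqref{Cd} reduces to the Stein--Wainger oscillatory integral, for which Parissis \cite{Pa} confirmed a conjecture of Carbery, Wainger and Wright:
\begin{equation}\label{par}
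\sup_{\deg P\le d}\left|\,\mathrm{p.v.}\int_\R e^{iP(t)}\frac{dt}{t}\right|\approx1+\log d .
\end{equation}
The proofs of Theorem 0 use the doubling property of $\PP_d$, whose constant is exponential in $\dim\PP_d$. The explicit bound of Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{B+} is likewise exponential in a power of the doubling dimension.

The second question is the behavior as $p\to1$. For $d=1$, Di Plinio and Fragkos \cite{DF} obtained a weak-$L^p$ bound of order $(p-1)^{-1}$, which implies Antonov's estimate \cite{An} on $L\log L\log\log\log L$. A recent preprint \cite{OA} reaches $L\log L$ for $d=1$. Fragkos, Krause and Lacey \cite{FKL} reach $L\log L$ for the pure phases $\lambda y^2$. For the full operator with $d\ge2$, we know of no earlier bound of order $(p-1)^{-1}$; the constants in \cite{B+} contain a higher power.

Our main result answers the first question. It also extends the bound of order $(p-1)^{-1}$ to all degrees.

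\begin{theorem}\label{main}
Let $d\ge1$. With implicit constants independent of $d$, we have
\begin{align}
\|T_df\|_{L^p(\R^n)}&\lesssim_p(1+\log d)\,\|f\|_{L^p(\R^n)},&&1<p<\infty,\label{strong}\\
\|T_df\|_{L^{p,\infty}(\R^n)}&\lesssim\frac{1+\log d}{p-1}\,\|f\|_{L^p(\R^n)},&&1<p\le2.\label{weak}
\end{align}
The factor $1+\log d$ is optimal in every dimension: for the kernel $\K(x,y)=(x_1-y_1)/|x-y|^{n+1}$ and all $1<p<\infty$, we have $\|T_d\|_{L^p\to L^{p,\infty}}\gtrsim1+\log d$.
\end{theorem}

\begin{corollary}\label{torus}
For $1<p<\infty$, the operator \eqref{Cd} satisfies
\[
\|C_d\|_{L^p(\TT)\to L^p(\TT)}\approx_p\|C_d\|_{L^p(\TT)\to L^{p,\infty}(\TT)}\approx_p1+\log d .
\]
\end{corollary}

\begin{corollary}\label{ant}
Let $\Psi(t)=t\log(e+t)\log\log\log(e^{e^e}+t)$. For all $\lambda>0$,
\[
\big|\{T_df>(1+\log d)\lambda\}\big|\lesssim\int_{\R^n}\Psi\big(|f|/\lambda\big).
\]
\end{corollary}

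To our knowledge, \eqref{weak} and Corollary \ref{ant} are new already for the quadratic operator of \cite{L1}. We do not reach $L\log L$; see Section 9.

The proof uses neither Theorem 0 nor Carleson's theorem. Its general scheme is that of \cite{Ca,Hu}: count the phases with large local Fourier coefficients by Bessel's inequality, and pay for their number with an exponential estimate. A related count appears in \cite{U}. We pass to dyadic operators by the averaging method of Petermichl \cite{Pe} and Hyt\"onen \cite{Hy1}, which was applied to linear phases in \cite{OA}. The main new ingredient is Proposition \ref{count}, which makes the count polynomial in $d$.

\section{\bf Preliminaries and outline of the proof}

After discretization, the value of our operator at $x$ for a phase $P$ is a sum over the dyadic cubes containing $x$. Each term is controlled by local averages of $fe^{iP}$. We group the terms according to the size $\ep$ of these averages. For bounded $f$, each group is treated in two steps.

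(A) \emph{Counting.} Descend through the cubes containing $x$. Once $P$ has produced about $(1+\log d)\log(2/\ep)$ terms of size $\ep$, it agrees on all smaller cubes, up to a constant and a small error, with a phase from a fixed list. The logarithm of the size of this list is also about $(1+\log d)\log(2/\ep)$.

(B) \emph{One phase.} For a fixed phase, the sum of the terms of size $\ep$ has exponential tails at the scale $\ep^{1/3}$. A union bound over the list therefore costs only the logarithm of its size.

The difficulty lies in (A). Two phases can correlate on a cube even though their difference oscillates there by $2^{cd}$. Simply waiting until they become close would cost about $d$ scales. We show that before they become close, they can correlate on only $O(\log d)$ scales. This remains true if each scale is weighted by the logarithm of its distance from the preceding one. The weighted statement lets us describe the relevant scales of $P$ with $O(\log d)$ bits. A tensor power argument then counts the phases with a given description.

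\section{\bf Notations}

We write $A:=1+\log d$ and $p'=p/(p-1)$. Implicit constants, and the constants $C,C_0,C_1,C_2$, depend only on $n$ and $T$ unless a subscript says otherwise. We put $\av{F}_K=|K|^{-1}\int_KF$ and
\[
M_pf(x)=\sup_{K\ni x}\av{|f|^p}_K^{1/p},
\]
where the supremum is over all cubes.

Let $\D$ be a dyadic grid. For $K\in\D$, let $\ch^a(K)$ be the set of its descendants of generation $a$. The function $E_K^aF$ equals $\av{F}_I$ on each $I\in\ch^a(K)$ and vanishes off $K$. The \emph{gap} between nested cubes $K'\subseteq K$ is $\log_2(\side K/\side K')$. We denote by $\D_0$ the set of cubes of $\D$ with side between $2^{-k_0}$ and $2^{k_0}$. No estimate will depend on $k_0$.

For a polynomial $R$ define the seminorm
\[
\|R\|_K:=\diam(K)\,\sup_K|\nabla R| .
\]
It bounds the oscillation of $R$ on $K$, and
\begin{equation}\label{halve}
\|R\|_{K'}\le2^{-\gamma}\|R\|_K\quad\text{if $K'\subseteq K$ with gap $\gamma$.}
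\end{equation}

\section{\bf Discretization}

\begin{definition}
A \emph{model operator of complexity $m$} is a sum $S=\sum_{K\in\D}S_K$ of one of three types.

(I) For fixed $a,b\ge0$, with $m=\max(a,b)+1$,
\[
S_KF=\sum_{I\in\ch^a(K)}\sum_{J\in\ch^b(K)}c_{IJK}\,(F,h_I)\,h_J,\qquad|c_{IJK}|\le\frac{|I|^{1/2}|J|^{1/2}}{|K|}.
\]
Here $h_I$ runs over the $L^2$-normalized Haar functions of mean zero on $I$.

(II) $S_KF=\av{F}_K\,\varphi_K$.

(III) $S_KF=\av{F\varphi_K}_K\,\one_K$.

In (II) and (III) we set $a=b=0$ and $m=1$. The function $\varphi_K$ is supported on $K$, is constant on its children and has mean zero, and $\sum_{K\subseteq J}\|\varphi_K\|_\infty^2|K|\le|J|$ for all $J\in\D$.
\end{definition}

These operators are uniformly bounded on $L^2$, and they are the strong limits of the sums over $\D_0$ as $k_0\to\infty$. We use Hyt\"onen's representation theorem \cite{Hy1,Hy2} in the following form. There are $\sigma>0$, a constant $C_T$, a random dyadic grid $\D^\omega$, and model operators $S^{a,b}_\omega,\Pi_\omega,\Pi'_\omega$ on $\D^\omega$ of types (I), (II), (III) respectively, such that
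\begin{equation}\label{rep}
(TF,h)=C_T\,\mathbb{E}_\omega\Big[\sum_{a,b\ge0}2^{-\sigma\max(a,b)}(S_\omega^{a,b}F,h)+(\Pi_\omega F,h)+(\Pi'_\omega F,h)\Big].
\end{equation}
This is stated there for test functions. It extends to all $F,h\in L^2$ by continuity.

Fix a model operator, and define two seminorms
\[
c_K(F):=\av{|E^m_KF|}_K,\qquad\delta_K(F):=\av{|E_K^{a+1}F-E_K^aF|}_K .
\]
Then $\frac12\delta_K(F)\le c_K(F)\le\av{|F|}_K$. The function $S_KF$ is supported on $K$ and is constant on each cube of $\ch^m(K)$. For the three types we have, respectively,
\begin{equation}\label{types}
|S_KF|\lesssim\delta_K(F),\qquad|S_KF|\le c_K(F)\|\varphi_K\|_\infty,\qquad|S_KF|\le\delta_K(F)\|\varphi_K\|_\infty .
\end{equation}
In particular $|S_KF|\lesssim c_K(F)$ in all cases.

For $j\ge0$ choose smooth functions $0\le\chi_j\le1$, supported in $[2^{-j-1},2^{-j+1}]$, with $|\chi_j'|\lesssim2^j$ and $\sum_j\chi_j=1$ on $(0,1]$. Set
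\[
S_{K,j}(F):=\chi_j(c_K(F))\,S_KF .
\]
If $\av{|F|}_K\le1$, then $S_KF=\sum_jS_{K,j}(F)$. The pieces are not linear in $F$, but for $|\theta|=1$ they satisfy
\begin{equation}\label{lip}
|S_{K,j}(F)|\lesssim2^{-j},\qquad|S_{K,j}(F)-\theta S_{K,j}(F')|\lesssim\av{|F-\theta F'|}_K .
\end{equation}
To check the second bound, note that $\theta S_{K,j}(F')=S_{K,j}(\theta F')$, so we may take $\theta=1$. By symmetry we may assume $\chi_j(c_K(F'))\ne0$, so that $|S_KF'|\lesssim2^{-j}$. Now write the difference as
\[
\chi_j(c_K(F))\,S_K(F-F')+\big[\chi_j(c_K(F))-\chi_j(c_K(F'))\big]S_KF'.
\]

\section{\bf Quantifying the interactions between phases}

We first need a Remez inequality in which local growth replaces the degree. It is of the type proved by Brudnyi \cite{Br}, and we include a proof.

\begin{lemma}\label{remez}
Let $q\not\equiv0$ be a polynomial on $\mathbb{C}^n$, and let $\mu(r)=\max_{|z|\le r}\log|q(z)|$. If $Y$ is a subset of the real unit ball with $|Y|\ge\tau$, where $0<\tau\le\frac12$, then
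\[
\mu(1)\le\sup_Y\log|q|+C\log(1/\tau)\,\big(\mu(8)-\mu(1)\big).
\]
\end{lemma}

\begin{proof}
First let $v$ be a constant minus the logarithm of the modulus of a nonzero polynomial in one variable, with $v\ge0$ on $|\zeta|<2$. We claim that for $|\zeta_0|\le1$ and $Z\subseteq[-1,1]$ of positive measure,
\begin{equation}\label{onedim}
\av{v}_Z\lesssim\log(4/|Z|)\,v(\zeta_0).
\end{equation}
By the Riesz decomposition, $v$ is the sum of a nonnegative harmonic function and finitely many Green functions $\Gamma(\cdot,\xi)$ of the disc. Harnack's inequality gives \eqref{onedim} for the harmonic part and for the terms with $|\xi|\ge3/2$. If $|\xi|<3/2$, then $\Gamma(\zeta_0,\xi)\gtrsim1$, while $\Gamma(t,\xi)\le\log(3/|t-\xi|)$ on $[-1,1]$. This proves the claim.

Now let $v=\mu(8)-\log|q|$. Choose $z_0=x_0+ix_1$ with $|z_0|\le1$ and $v(z_0)=\mu(8)-\mu(1)$. Apply \eqref{onedim} on the line $\zeta\mapsto x_0+\zeta x_1$, with $\zeta_0=i$ and $Z=[-1,1]$. We get a real point $y_0$ with $|y_0|\le2$ and $v(y_0)\lesssim v(z_0)$.

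By polar coordinates about $y_0$, there is a real unit vector $e$ such that $Z=\{t\in[0,1]:y_0+3te\in Y\}$ has measure $\gtrsim\tau$. Apply \eqref{onedim} on the line $\zeta\mapsto y_0+3\zeta e$, with $\zeta_0=0$. This gives $\inf_Yv\lesssim\log(1/\tau)v(z_0)$, which implies the lemma.
\end{proof}

Fix $m\ge1$ and an integer $\ell\ge\max(3,mn)$, and put $\eta=2^{-\ell}$.

\begin{definition}
The \emph{correlation} of $R\in\PP_d$ on $K$ is
\[
\beta_K(R):=\max_{I\in\ch^m(K)}|\av{e^{iR}}_I| .
\]
The cube $K$ is \emph{resonant} for $R$ if $\beta_K(R)\ge\eta^6$. The \emph{weight} of a gap $\gamma\ge\ell$ is the positive integer $w(\gamma):=\lfloor\log_2(1+\gamma/\ell)\rfloor$.
\end{definition}

Since $\|R'\|_K$ bounds the oscillation of $R'$ on $K$,
\begin{equation}\label{stable}
|\beta_K(R+R')-\beta_K(R)|\le\|R'\|_K .
\end{equation}

\begin{lemma}\label{two}
There is an integer $C_1$ such that the following holds for all $R\in\PP_d$, with
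\[
W:=C_1d\ell,\qquad\Lambda:=2^{C_1(A+\ell)} .
\]

{\rm(i)} If $K$ is resonant for $R$, then $\|R\|_K\le2^W$.

{\rm(ii)} Let $K_0\subset\dots\subset K_s$ be resonant for $R$, with consecutive gaps $\gamma_1,\dots,\gamma_s\ge\ell$. If $\sum_kw(\gamma_k)>C_1A$, then $\|R\|_{K_0}\le\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $R$ is not constant. Fix $x\in K$ in (i), or $x\in K_0$ in (ii). Set
\[
V(r)=\log_2\Big(\sqrt n\,r\max_{1\le\nu\le n}\ \max_{z\in\mathbb{C}^n,\,|z-x|\le r}|\partial_\nu R(z)|\Big),\qquad D(r)=V(8r)-V(r).
\]
Restrict to complex lines through $x$. By Hadamard's three circles theorem, $V$ is increasing and convex in $\log r$. Since $\deg\partial_\nu R\le d-1$, we also have $D(r)\le3d$. If $K\ni x$ has diameter $r$, then $\|R\|_K\le2^{V(r)}$. We claim that if $K$ is moreover resonant, then
\begin{equation}\label{key}
V(r)\le C_0(A+\ell)+C_0\ell D(r)
\end{equation}
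for some constant $C_0\ge1$.

Take $I\in\ch^m(K)$ with $|\av{e^{iR}}_I|\ge\eta^6$. Let $\nu$ attain the maximum in $V(r)$, and put
\[
q=\partial_\nu R,\qquad Y=\{y\in I:r|q(y)|\le\lambda\}.
\]
A line in the $\nu$th coordinate direction meets $I\setminus Y$ in $O(d)$ intervals on which $q$ is monotone and $|q|>\lambda/r$. By the first derivative test and the bound $r/\side I\lesssim\eta^{-1}$,
\[
\Big|\int_{I\setminus Y}e^{iR}\Big|\lesssim d\,\eta^{-1}\lambda^{-1}|I| .
\]
With $\lambda=Cd\eta^{-7}$ it follows that $|Y|\ge\eta^6|I|/2\gtrsim\eta^7r^n$. Lemma \ref{remez}, applied to $z\mapsto q(x+rz)$, now gives \eqref{key}.

Part (i) follows from \eqref{key}, since $A\le d$ and $D\le3d$.

For (ii), take $C_1\ge2C_0$ and suppose that $\|R\|_{K_0}>\Lambda$. With $r_k=\diam K_k$, we then have $V(r_k)>2C_0(A+\ell)$ for all $k$. So \eqref{key} gives
\[
V(r_k)\le2C_0\ell D(r_k)\le6C_0d\ell .
\]
Since $\gamma_k\ge3$, convexity and Bernoulli's inequality give
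\begin{align*}
V(r_k)&\ge V(r_{k-1})+\frac{\gamma_k}{3}D(r_{k-1})\\
&\ge\Big(1+\frac{\gamma_k}{6C_0\ell}\Big)V(r_{k-1})\ge2^{w(\gamma_k)/(6C_0)}\,V(r_{k-1}).
\end{align*}
But $V(r_s)/V(r_0)\le3d$. Hence $\sum_kw(\gamma_k)\le6C_0\log_2(3d)$, which is at most $C_1A$ if $C_1$ is large enough.
\end{proof}

\section{\bf The main ingredients}

We now state the two propositions corresponding to steps (A) and (B). Their proofs are given in Section 8. The parameters $m,\ell,\eta$ are as in Section 5.

\begin{definition}
Given a function $g$, a cube $K\in\D_0$ is \emph{large} for $P\in\PP_d$ if $|\av{ge^{iP}}_I|\ge\eta$ for some $I\in\ch^m(K)$.
\end{definition}

\begin{proposition}\label{count}
Let $g\in L^2(\R^n)$ with $|g|\le1$. There are an integer $N\le C_2A\ell$, a set $E\subset\R^n$ and a finite family $\T\subset\D_0\times\PP_d$ with
\[
|E|\le\eta\|g\|_2^2,\qquad\sum_{(J,Q)\in\T}|J|\le2^{C_2A\ell}\|g\|_2^2,
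\]
and with the following property. Let $x\notin E$ and $P\in\PP_d$. List the cubes that contain $x$ and are large for $P$ as $K_1\supsetneq K_2\supsetneq\cdots$. If there are at least $N$ of them, then some $(J,Q)\in\T$ satisfies
\[
K_N\subseteq J\qquad\text{and}\qquad\|P-Q\|_{K_N}\le\eta .
\]
\end{proposition}

\begin{proposition}\label{tree}
Let $S$ be a model operator of complexity $m$. Let $\G\subseteq\D_0$ be closed under taking ancestors in $\D_0$, and suppose that $\av{|F|}_K\le1$ for all $K\in\G$. For $j\ge0$ and $J\in\D_0$, set
\[
U_{J,j}(F):=\max_k\Big|\sum_{K\in\G,\ K\subseteq J,\ \side K\ge2^k}S_{K,j}(F)\Big| .
\]
Then for all $u\ge1$,
\[
\big|\{x\in J:U_{J,j}(F)(x)>Cm2^{-j/3}u\}\big|\le2^{-u}|J| .
\]
\end{proposition}

\section{\bf Proof of the main theorem}

\subsection{The estimate for model operators}

Let $S$ be a model operator of complexity $m$, with the sum restricted to $\D_0$. Put $S_*f=\sup_{P\in\PP_d}|S(fe^{iP})|$. Let $1<p\le2$, $f\in L^p$ and $G=\{M_pf\le1\}$. We prove that for $t\ge1$,
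\begin{equation}\label{good}
\big|\{x\in G:S_*f(x)>Cm^2A(p'+t)\}\big|\le2^{-t}\|f\|_p^p .
\end{equation}

Let $\G$ consist of the cubes of $\D_0$ that meet $G$. Then $\av{|f|^p}_K\le1$ for $K\in\G$, and every cube of $\D_0$ containing a point of $G$ belongs to $\G$. Fix $j\ge0$ and set
\[
\ep=2^{-j},\qquad L=(4/\ep)^{1/(p-1)},\qquad g=L^{-1}f\one_{\{|f|\le L\}},
\]
\[
\ell=\ell_j=\lceil(j+2)p'+mn+t\rceil,\qquad\eta=2^{-\ell}.
\]
Since $|g|\le\min(1,|f|)$, we have $\|g\|_2^2\le\|f\|_p^p$.

Suppose that $K\in\G$ and $S_{K,j}(fe^{iP})\not\equiv0$. Then $c_K(fe^{iP})\ge\ep/2$, while $\av{|f-Lg|}_K\le L^{1-p}=\ep/4$. Therefore
\[
c_K(ge^{iP})\ge\frac{\ep}{4L}=2^{-(j+2)p'}\ge\eta .
\]
Thus every such cube $K$ is large for $P$.

Apply Proposition \ref{count} to $g$. For each $(J,Q)\in\T$, apply Proposition \ref{tree} to $F=fe^{iQ}$ with $u=(C_2+1)A\ell$. Let $E_j$ be the union of $E$ and all the resulting exceptional sets. Then $|E_j|\le2^{1-\ell_j}\|f\|_p^p$. Off $E_j$ we have
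\begin{equation}\label{list}
U_{J,j}(fe^{iQ})\lesssim m2^{-j/3}A\ell\qquad\text{for all }(J,Q)\in\T .
\end{equation}

Fix $x\in G\setminus E_j$ and $P\in\PP_d$, and consider $\sum_{K\ni x}S_{K,j}(fe^{iP})(x)$. If fewer than $N$ cubes containing $x$ are large for $P$, this sum is $O(\ep N)$ by \eqref{lip}.

Otherwise, take $K_N$ and $(J,Q)$ from Proposition \ref{count}. The cubes strictly containing $K_N$ again contribute $O(\ep N)$. Put $\theta=e^{i(P-Q)(x)}$. If $x\in K\subseteq K_N$ with gap $\gamma$, then $|e^{iP}-\theta e^{iQ}|\le2^{-\gamma}\eta$ on $K$, by \eqref{halve}. So \eqref{lip} gives
\[
\Big|\sum_{x\in K\subseteq K_N}S_{K,j}(fe^{iP})(x)\Big|\le\Big|\sum_{x\in K\subseteq K_N}S_{K,j}(fe^{iQ})(x)\Big|+C\eta .
\]
The first term on the right is at most $2U_{J,j}(fe^{iQ})(x)$, which is controlled by \eqref{list}. In both cases the whole sum is $O(m2^{-j/3}A\ell_j)$.

Summing in $j$, we find on $G\setminus\bigcup_jE_j$ that
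\[
S_*f\lesssim mA\sum_{j\ge0}2^{-j/3}\ell_j\lesssim m^2A(p'+t).
\]
Since $\sum_j2^{1-\ell_j}\le2^{-t}$, this proves \eqref{good}.

Next let $0<\lambda<1$. Apply \eqref{good} to $f/\lambda$ with $t=1$, and use the maximal theorem. This gives
\[
|\{S_*f>Cm^2Ap'\lambda\}|\lesssim\lambda^{-p}\|f\|_p^p .
\]
Integrating this bound for small values and \eqref{good} for large ones, we obtain
\begin{equation}\label{Lq}
\|S_*f\|_{L^q(G)}\lesssim_qm^2Ap'\,\|f\|_p^{p/q},\qquad3\le q<\infty .
\end{equation}
The set $G$ does not depend on the dyadic grid. This allows us to average over the grids without loss as $p\to1$.

\subsection{Ending the proof of the upper bounds}

The truncated integrals defining $T_d$ are continuous in $P$, and they converge under truncation of $f$. So by Fatou's lemma we may assume that $f$ is bounded with compact support, and that $P$ ranges over a finite set $\mathcal{Q}\subset\PP_d$. Let
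\[
Hf=\max_{P\in\mathcal{Q}}|T(fe^{iP})| .
\]
With $P$ restricted to $\mathcal{Q}$, the bound \eqref{Lq} passes to the limit $k_0\to\infty$.

Given a bounded $h\ge0$ with bounded support contained in $G$, choose functions $h_P$ with disjoint supports such that
\[
\sum_P|h_P|=h,\qquad\int h\,Hf=\sum_P(T(fe^{iP}),h_P).
\]
Insert \eqref{rep} and apply \eqref{Lq} to each model operator. The factor $m^2$ is summable against $2^{-\sigma\max(a,b)}$. By duality,
\[
\|Hf\|_{L^q(G)}\lesssim_qAp'\|f\|_p^{p/q},\qquad3\le q<\infty .
\]

Take $q=3$ and use $|G^c|\lesssim\|f\|_p^p$. We get $|\{Hf>Ap'\}|\lesssim\|f\|_p^p$, so by homogeneity
\begin{equation}\label{Hweak}
\|Hf\|_{p,\infty}\lesssim Ap'\|f\|_p,\qquad1<p\le2 .
\end{equation}
If instead $|f|\le\one_X$, then $G=\R^n$, and the choice $p=2$ gives
\begin{equation}\label{Hres}
\|Hf\|_q\lesssim_qA|X|^{1/q},\qquad3\le q<\infty .
\end{equation}

Cotlar's inequality \cite[Section 4.2]{Gr} bounds the maximal truncation of $TF$ by $C(M_{1/2}(TF)+M_1F)$. Hence the supremum of our truncated integrals over $P\in\mathcal{Q}$ is at most
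\[
C\big(M_{1/2}(Hf)+M_1f\big).
\]
The operator $M_{1/2}$ is bounded on $L^q$, and it is bounded on $L^{p,\infty}$ uniformly for $1\le p\le2$. So \eqref{Hweak} and \eqref{Hres} hold with $T_d$ in place of $H$.

The first of these is \eqref{weak}. The second implies $\|T_d\|_{L^{q,1}\to L^q}\lesssim_qA$ for all $q\ge3$. The Marcinkiewicz interpolation theorem now gives \eqref{strong}.

\subsection{The lower bound and the corollaries}

By \eqref{par}, choose a polynomial $P$ of one variable, of degree at most $d$, whose integral has modulus $\gtrsim A$. In polar coordinates,
\[
\int_{r_1<|y|<r_2}\frac{y_1e^{iP(y_1)}}{|y|^{n+1}}\,dy=\int_{e\in S^{n-1},\,e_1>0}e_1\int_{r_1e_1<|t|<r_2e_1}e^{iP(t)}\frac{dt}{t}\,de .
\]
By dominated convergence, this has modulus $\gtrsim A$ for suitable $r_1,r_2$. Take $f=\one_{B(0,2r_2)}$, and at the point $x$ use the phase $y\mapsto P(x_1-y_1)$. Then $T_df\gtrsim A$ on $B(0,r_2)$. This completes the proof of Theorem \ref{main}. \qed

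\begin{proof}[Proof of Corollary \ref{torus}]
On $\TT$ we have $C_df\le T_d(f\one_{[-1,1]})$ for the Hilbert kernel, which gives the upper bounds. For the lower bounds, take $f\equiv1$ and the phases $P(\rho y)$ with $\rho\to\infty$. Then $C_d1\gtrsim A$ by \eqref{par}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ant}]
The deduction from \eqref{weak} is standard; compare \cite{DP}. By scaling and the doubling property of $\Psi$, it suffices to show that $|\{T_df>CA\}|\lesssim\int\Psi(|f|)$.

The part of $f$ where $|f|\le2$ is handled by the $L^2$ bound. For $k\ge1$, let $f_k$ be the part where $2^{2^{k-1}}<|f|\le2^{2^k}$. Put $a_k=2^k\|f_k\|_1$ and $v_k=T_df_k/A$. Then \eqref{weak} with $p=1+2^{-k}$ gives
\[
|\{v_k>\lambda\}|\lesssim a_k/\lambda\qquad\text{for }\lambda\ge k^{-2}.
\]
Consequently
\[
|\{v_k>1\}|\lesssim a_k,\qquad\int_{\{k^{-2}<v_k\le1\}}v_k\lesssim a_k(1+\log k).
\]
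Since $\sum k^{-2}<2$, Chebyshev's inequality yields
\[
\Big|\Big\{\sum_kv_k>3\Big\}\Big|\lesssim\sum_ka_k(1+\log k)\lesssim\int\Psi(|f|).\qedhere
\]
\end{proof}

\section{\bf The proofs of Propositions 1 and 2}

We begin with the tensor power argument. Let $g$ be as in Proposition \ref{count}, and let $W,\Lambda$ be as in Lemma \ref{two}. Since $w(W)\lesssim A$, the integer
\[
B:=2\big(\lceil C_1A\rceil+w(W)+1\big)
\]
satisfies $B\lesssim A$. For $J\in\D_0$, consider the cubes containing $J$ with gap at most $W$. Let $\PP(J)$ be the set of $P\in\PP_d$ for which at least $B\ell+1$ of these cubes are large.

\begin{lemma}\label{cover}
The set $\PP(J)$ is covered by at most $2^{CA\ell}$ balls of radius $\Lambda$ for the seminorm $\|\cdot\|_J$.
\end{lemma}

\begin{proof}
Given $P\in\PP(J)$, list its large cubes containing $J$ in increasing order. Let $K_k$ be the one in position $k\ell+1$, for $1\le k\le B$, and put $K_0=J$. The gap $\gamma_k$ between $K_{k-1}$ and $K_k$ lies in $[\ell,W]$. Write $w_k=w(\gamma_k)$.

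Let $s$ be the first index for which $w:=w_1+\dots+w_s\ge B$. Then $s\le B$ and $w\le2B$. For $1\le k\le s$, choose $I_k\in\ch^m(K_k)$ with $|\av{ge^{iP}}_{I_k}|\ge\eta$. We call $(\gamma_k,I_k)_{k\le s}$ the \emph{pattern} of $P$.

There are at most $2^{2B}$ possible sequences $(w_k)$. Given $w_k$, there are at most $2^{w_k+1}\ell$ choices of $\gamma_k$, and then at most $2^{mn}\le2^\ell$ choices of $I_k$. So there are at most $2^{CB\ell}$ patterns.

Fix a pattern. On the probability space $\Omega=I_1^{w_1}\times\dots\times I_s^{w_s}$ with normalized Lebesgue measure, define
\[
\mathbf{g}(y_1,\dots,y_w)=\prod_\nu g(y_\nu),\qquad\mathbf{e}_P(y_1,\dots,y_w)=\prod_\nu e^{iP(y_\nu)} .
\]
We have $|\mathbf{g}|\le1$, and every $P$ with this pattern satisfies $|\int_\Omega\mathbf{g}\,\mathbf{e}_P|\ge\eta^w$.

Suppose that $Z$ such polynomials satisfy $|\int_\Omega\mathbf{e}_P\overline{\mathbf{e}_{P'}}|\le\eta^{3w}$ pairwise. Add the functions $\mathbf{e}_P$ with suitable unimodular coefficients and apply the Cauchy--Schwarz inequality. This gives
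\[
Z^2\eta^{2w}\le Z+Z^2\eta^{3w},
\]
so $Z\le2\eta^{-2w}\le2^{CB\ell}$.

Take a maximal family of this kind. Every $P$ with the given pattern then has a partner $P'$ in the family for which
\[
\prod_{k=1}^s\big|\av{e^{i(P-P')}}_{I_k}\big|^{w_k}>\eta^{3w}.
\]
Hence the indices $k$ with $|\av{e^{i(P-P')}}_{I_k}|\ge\eta^6$ have total weight at least $w/2\ge B/2$. The corresponding cubes $K_k$ are resonant for $P-P'$.

For each of these cubes except the smallest, the gap to the preceding one is at least $\gamma_k$. So the gaps of this chain have total weight at least $B/2-w(W)>C_1A$. Lemma \ref{two}(ii) and \eqref{halve} give $\|P-P'\|_J\le\Lambda$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{count}]
\emph{Step 1: selecting seeds.} Only finitely many cubes of $\D_0$ are large for some polynomial, because $g\in L^2$. Run through these cubes in order of decreasing size. At the cube $K$, consider the seeds $(J,Q)$ chosen so far with $J\supseteq K$. Suppose that there are fewer than $\eta^{-5}$ of them, and that there is a $P$ for which $K$ is large and
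\[
\beta_K(P-Q)\le\eta^5\quad\text{for all these seeds.}
\]
Then declare $(K,P)$ a seed and repeat. Otherwise pass to the next cube. Each point lies in the cubes of at most $\eta^{-5}$ seeds. Let $E$ be the set where this number is attained.

Enumerate the seeds as $(J_\nu,Q_\nu)$, in the order of selection. Choose $I_\nu\in\ch^m(J_\nu)$ and $|\theta_\nu|=1$ so that $\phi_\nu=\theta_\nu e^{iQ_\nu}\one_{I_\nu}$ satisfies $\int g\phi_\nu\ge\eta|I_\nu|$.

If $\nu'<\nu$ and $I_{\nu'}$ meets $I_\nu$, then $J_{\nu'}\supseteq J_\nu$ and $I_{\nu'}\supseteq I_\nu$. Hence $|(\phi_\nu,\phi_{\nu'})|\le\eta^5|I_\nu|$. For each $\nu$ there are fewer than $\eta^{-5}$ such indices $\nu'$. Therefore $\|\sum\phi_\nu\|_2^2\le3\sum|I_\nu|$. By the Cauchy--Schwarz inequality, $\sum|I_\nu|\le3\eta^{-2}\|g\|_2^2$, and so
\begin{equation}\label{bessel}
\sum_\nu|J_\nu|\le3\eta^{-3}\|g\|_2^2,\qquad|E|\le3\eta^2\|g\|_2^2\le\eta\|g\|_2^2 .
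\end{equation}

\emph{Step 2: the family $\T$.} Call $K\in\D_0$ \emph{active} if there are two seeds $(J,Q)$ and $(J',Q')$ with $K\subseteq J\cap J'$ and
\[
\eta^6<\|Q-Q'\|_K\le2^{W+1}.
\]
By \eqref{halve}, a point lies in at most $\eta^{-10}(W+6\ell+2)$ active cubes.

Let $\T$ consist of the seeds together with the following pairs $(J,Q)$. The cube $J\in\D_0$ lies in an active cube with gap at most $W$, and $Q$ is the center of one of the balls given by Lemma \ref{cover} for $\PP(J)$.

Since $W=C_1d\ell$, each point lies in the cubes of at most $2^{CA\ell}$ pairs of $\T$. All these cubes are contained in $\bigcup_\nu J_\nu$. So \eqref{bessel} gives the required bound on $\sum_\T|J|$.

\emph{Step 3: approximating a given phase.} Put
\[
N_0=B\ell+1,\qquad N=N_0+\lceil\log_2(\Lambda/\eta)\rceil\lesssim A\ell .
\]
Let $x$, $P$ and $K_1,\dots,K_N$ be as in the statement, and write $K^*=K_{N_0}$. By \eqref{halve}, it suffices to find $(J,Q)\in\T$ with $K^*\subseteq J$ and $\|P-Q\|_{K^*}\le\Lambda$.

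Since $x\notin E$, the selection at $K_k$ was not stopped by the limit on the number of seeds. So for each $k\le N_0$ there is a seed $(J^k,Q^k)$ with $J^k\supseteq K_k$ and
\[
\beta_{K_k}(P-Q^k)>\eta^5 .
\]
By Lemma \ref{two}(i), $\|P-Q^k\|_{K_k}\le2^W$. There are three cases.

(a) The gap between $K^*$ and $K_1$ exceeds $W$. Then $\|P-Q^1\|_{K^*}\le1$, and we use the seed $(J^1,Q^1)$.

(b) This gap is at most $W$, and one of $K_1,\dots,K_{N_0}$ is active. Then $P\in\PP(K^*)$, and $\T$ contains a pair $(K^*,Q)$ with $\|P-Q\|_{K^*}\le\Lambda$.

(c) None of $K_1,\dots,K_{N_0}$ is active. For $k\le N_0$, the triangle inequality and \eqref{halve} give $\|Q^k-Q^1\|_{K_k}\le2^{W+1}$. Since $K_k$ is not active, this forces $\|Q^k-Q^1\|_{K_k}\le\eta^6$. By \eqref{stable},
\[
\beta_{K_k}(P-Q^1)\ge\eta^5-\eta^6\ge\eta^6 .
\]
Thus all these cubes are resonant for the single polynomial $P-Q^1$. The chain $K^*=K_{B\ell+1}\subset K_{(B-1)\ell+1}\subset\dots\subset K_1$ has $B>C_1A$ gaps, each at least $\ell$. Lemma \ref{two}(ii) gives $\|P-Q^1\|_{K^*}\le\Lambda$, and we again use $(J^1,Q^1)$.
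\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{tree}]
Put $\ep=2^{-j}$ and $U_J=U_{J,j}(F)$. For cubes $J$ of side less than $2^{-k_0}$, put $U_J=0$.

\emph{Step 1: small averages have small total variance.} We claim that
\begin{equation}\label{var}
\sum_{K\in\G,\ K\subseteq J,\ c_K(F)\le2\ep}\delta_K(F)^2|K|\lesssim\ep(m+j)|J| .
\end{equation}
We may assume $J\in\G$, since otherwise the sum is empty. By taking real and imaginary parts, we may also assume that $F$ is real.

Define $\Phi$ on $\R$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(t)=(\ep+|t|)^{-1}$. Then $0\le\Phi(t)\le|t|\log(1+|t|/\ep)$. By Taylor's formula, for every cube $I$,
\[
\kappa_I:=\int_I\big[\Phi(E_I^1F)-\Phi(\av{F}_I)\big]\ge\frac12\int_I\frac{|E^1_IF-\av{F}_I|^2}{\ep+|E_I^1F|+|\av{F}_I|}.
\]

Let $\mathcal{I}$ be the set of descendants, of generations $0,\dots,a$, of the cubes $K\in\G$ with $K\subseteq J$. This finite set is closed under taking ancestors inside $J$. Every child $I'$ of a cube of $\mathcal{I}$ lies at most $m$ generations below a cube of $\G$, so $|\av{F}_{I'}|\le2^{mn}$. The sum of the $\kappa_I$ telescopes, and we obtain
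\[
\sum_{I\in\mathcal{I}}\kappa_I\le\log(1+2^{mn}/\ep)\int_J|F|\lesssim(m+j)|J| .
\]
If $c_K(F)\le2\ep$, then $\av{\ep+|E_K^{a+1}F|+|E_K^aF|}_K\le5\ep$. The Cauchy--Schwarz inequality then gives
\[
\delta_K(F)^2|K|\le10\,\ep\sum_{I\in\ch^a(K)}\kappa_I .
\]
Summing over $K$ proves \eqref{var}.

\emph{Step 2: the mean of $U_J$.} We claim that for all $J$,
\begin{equation}\label{mean}
\av{U_J}_J\le\rho:=C\big(\ep(m+j)\big)^{1/2}.
\end{equation}
Only cubes with $c_K(F)\le2\ep$ contribute to $U_J$. For types (I) and (II), $S_{K,j}(F)$ is a combination of Haar functions of the cubes in $\ch^b(K)$. The partial sums therefore form a martingale, and Doob's inequality gives
\[
\|U_J\|_2^2\lesssim\sum_{K\in\G,\ K\subseteq J}\|S_{K,j}(F)\|_2^2 .
\]
By \eqref{types}, the right side is bounded by a multiple of the sum in \eqref{var} for type (I), and by $C\ep^2|J|$ for type (II). For type (III),
\[
\int U_J\le\sum\delta_K(F)\|\varphi_K\|_\infty|K|,
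\]
where the sum is over the same cubes as in \eqref{var}. The Cauchy--Schwarz inequality, \eqref{var} and the condition on the $\varphi_K$ then give \eqref{mean}.

\emph{Step 3: the John--Nirenberg iteration.} The partial sum over $\side K\ge2^k$ is constant on dyadic cubes of side $2^{k-m}$. Let $k$ decrease, and stop at each point the first time that this sum exceeds $4\rho$ in modulus. The set where we stop at time $k$ is a union of cubes of side $2^{k-m}$.

Call all these stopping cubes $J'$. They are disjoint, and $\sum|J'|\le|J|/4$ by \eqref{mean}. Off their union we have $U_J\le4\rho$. On $J'$, the last partial sum before stopping has modulus at most $4\rho$. The next $m$ terms are $O(\ep)$ each, by \eqref{lip}, and all later terms come from cubes inside $J'$. Thus
\[
U_J\le4\rho+Cm\ep+U_{J'}\qquad\text{on }J'.
\]
By induction, $|\{U_J>u(4\rho+Cm\ep)\}|\le4^{-u}|J|$ for all integers $u\ge1$. Since $4\rho+Cm\ep\lesssim m2^{-j/3}$, the proposition follows.
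\end{proof}

\section{\bf Remarks}

1) The dependence on $d$ in Theorem \ref{main} is optimal for each fixed $p$. We do not claim that the dependence on $p$ in \eqref{weak} is optimal. Nor do we know whether the product $(1+\log d)p'$ can be replaced by a sum.

2) In view of \cite{OA}, it is natural to expect Corollary \ref{ant} with $\Psi(t)=t\log(e+t)$. We have not proved this. Our argument treats the phases through their pairwise differences, whereas \cite{OA} also exploits sums of many frequencies. In the other direction, Gabdullin's divergence theorem \cite{Ga} for Fourier series rules out every $\Psi(t)=o(t\sqrt{\log t})$, already for the Hilbert kernel and $d=1$.

\end{document}
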